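\documentclass{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\sH}{\mathsf{H}}
\DeclareMathOperator{\Kh}{Kh}
\DeclareMathOperator{\AKh}{AKh}
\DeclareMathOperator{\wrap}{wrap}

\title{Annular Khovanov homology and crossing numbers of satellites}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a satellite of an adequate knot $K$ with wrapping number $\eta$ has crossing number at least $\eta^2c(K)$. This settles the sharp form of the satellite crossing number conjecture for adequate companions, and in particular for alternating ones, with no restriction on the pattern.
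\end{abstract}

\maketitle

\section{Introduction}

The behavior of the crossing number under satellite operations is a long-standing problem in knot theory. Problem 1.67 of Kirby's list \cite{Kir} asks how the crossing number of a satellite compares with the crossing number $c(K)$ of its companion. The conjectured answer is that a satellite with wrapping number $\eta$ has at least $\eta^2c(K)$ crossings \cite{HTW,La2}. For arbitrary companions, Freedman and He \cite{FH} gave a lower bound in terms of the genus of $K$ and the square of the winding number, Lackenby \cite{La1} proved the bound $10^{-13}c(K)$, and Ketchell \cite{Ket} recently gave a bound that involves the wrapping number as well as $c(K)$. Much sharper estimates are known for adequate companions and particular patterns, such as parallels, cables and Whitehead doubles \cite{LT,Stong,Stoi,KL,KMc}; see also \cite{BM} for highly twisted satellites. The closest statement for general patterns is in a preprint of Jim\'enez Pascual \cite{JP}, which gives essentially half of the conjectured bound for adequate companions. We prove the full bound for these companions.

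Let $A$ be an annulus and let $V=A\times[0,1]$. A \emph{pattern} is any link $P$ in the interior of the solid torus $V$. Its \emph{wrapping number} $\wrap(P)$ is the least number of points in which it meets a meridian disk. If $P$ is oriented, its \emph{winding number} is its class in $H_1(V)=\Z$. The \emph{satellite} $P(K)$ is the image of $P$ when $V$ is identified with a neighborhood of the knot $K\subset S^3$ by the Seifert framing. Other framings are obtained by twisting $P$, which does not change $\wrap(P)$.

A diagram is \emph{$1$-adequate} if, in its all-$1$ resolution, the two arcs at each crossing lie on different circles. The notion of a \emph{$0$-adequate} diagram is defined in the same way. A knot is \emph{adequate} if it has a diagram with both properties. Every alternating knot is adequate.

\begin{thm}\label{main}
Let $K$ be an adequate knot. Then for every pattern $P$,
\[c(P(K))\ge\wrap(P)^2\,c(K).\]
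\end{thm}

Equality holds for the blackboard parallels of a minimal diagram of $K$. We make no claim about companions that are not adequate.

The proof has two steps. For a link $L\subset V$, let $d(L)$ be the largest annular grading in which the annular Khovanov homology $\AKh(L;\Q)$ is nonzero. The first step proves the theorem with $d$ in place of the wrapping number. It uses the spectral sequence obtained by resolving the crossings of the pattern inside the satellite.

\begin{thm}\label{breadth}
Let $K$ be an adequate knot, and let $L\subset V$ be an oriented link of winding number zero. Then the highest and lowest homological degrees of the Khovanov homology $\Kh(L(K);\Q)$ differ by at least $d(L)^2c(K)$.
\end{thm}

\begin{cor}\label{dbound}
If $K$ is adequate, then $c(L(K))\ge d(L)^2c(K)$ for every link $L\subset V$.
\end{cor}

\begin{rem}
The equality $d(L)=\wrap(L)$ is Grigsby's categorified wrapping conjecture; see \cite{Ma}. We neither prove it nor assume it. Its analogue for the Kauffman bracket, due to Hoste and Przytycki \cite{HP}, was disproved by Ren \cite{Ren}. The annular version \cite{Xie} of Kronheimer--Mrowka's spectral sequence \cite{KM} bounds $d(L)$ from below by a Thurston norm \cite{XZ}, but that norm can stay bounded while the wrapping number grows \cite{Ma}.
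\end{rem}

The second step passes from $d$ to the wrapping number. We take many parallel copies of $P$ and allow a comparatively small number of additional strands. Let $G\subset V$ be a finite graph, and decompose a regular neighborhood of $G$ into a ball for each vertex and a tube for each edge. A link is \emph{carried} by $G$ if it lies in this neighborhood and meets each tube in strands parallel to the edge. Inside the balls it is arbitrary.

\begin{thm}\label{flow}
Let $P$ be a pattern. There are a finite graph $G\subset V$, containing $P$ as a subgraph, and a constant $C$ with the following property. For every integer $N\ge1$ there are an integer $m\ge1$ and a link $L$ carried by $G$, with at most $m(N+1)$ strands along each edge of $P$ and at most $mC$ strands along each other edge, such that
\[d(L)\ge m\,(N\wrap(P)-2).\]
\end{thm}

This is a theorem of max-flow min-cut type. The link splitting spectral sequence \cite{BS,Ma} shows that the best value of $d$ is asymptotically a concave function of the numbers of strands. The skein exact sequence turns a supporting hyperplane of this function into a normal surface, much as trace identities produce trees in the work of Morgan and Shalen \cite{MS}. Xie and Zhang's detection theorem \cite{XZ} then forces this surface to have many planar components, and these see the wrapping number.

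\subsection*{Organization of the paper}
Section \ref{sec bg} collects the facts about annular Khovanov homology that we use. Section \ref{sec sat} studies the Khovanov homology of satellites and proves Theorem \ref{breadth} and Corollary \ref{dbound}. Section \ref{sec flow}, which is independent of Section \ref{sec sat}, proves Theorem \ref{flow}. Section \ref{sec cr} deduces Theorem \ref{main} and closes with two remarks.

\section{Background}\label{sec bg}

All link homologies have coefficients in $\Q$. The empty link is allowed.

\subsection{Annular Khovanov homology}
The annular Khovanov homology $\AKh(L)$ of an oriented link $L\subset V$ was defined in \cite{APS}. It has the homological and quantum gradings of Khovanov homology \cite{Kh}, and a third grading called the annular grading. We write $\AKh^p(L;k)$ for its part in homological degree $p$ and annular degree $k$. The group $\AKh(L)$ is nonzero and its set of annular degrees is symmetric about zero \cite{GLW}. Thus $d(L)\ge0$. This number does not depend on the orientation of $L$.

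\begin{prop}\label{dprop}
The function $d$ has the following properties.
\begin{itemize}
\item[(a)] We have $d(L)\le\wrap(L)$, and $d(L)$ has the parity of the winding number.
\item[(b)] If $L_0$ and $L_1$ are the two smoothings of a crossing of $L$ inside a ball in $V$, then $d(L)\le\max\{d(L_0),d(L_1)\}$.
\item[(c)] For any disjoint links $L$ and $L'$ we have $d(L\cup L')\ge d(L)+d(L')$. Equality holds if they project to disjoint concentric subannuli of $A$, or if $L'$ is an unknot bounding a disk disjoint from $L$.
\item[(d)] If $L$ is not contained in a ball in $V$, then $d(L)>0$.
\end{itemize}
\end{prop}

\begin{proof}
Parts (a) and (b), and the cases of equality in (c), are immediate from the chain complex. Martin \cite[Theorem 3.1]{Ma}, following Batson and Seed \cite{BS}, constructs a spectral sequence that preserves the annular grading, starts at $\AKh(L\cup L')$, and converges to the homology $\AKh(L)\otimes\AKh(L')$ of the concentric union. This gives (c). Xie and Zhang \cite[Theorem 1.3]{XZ} prove that $L$ lies in a ball if and only if $\AKh(L)$ is supported in annular degree zero. This gives (d).
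\end{proof}

By (b) and (c), any finite set of crossings can be smoothed in some way, and any split unknots can be deleted, without decreasing $d$. We will use this repeatedly.

\subsection{The annular cobordism category}
Let $\cC$ be Bar-Natan's category \cite[Section 11]{BN} of multicurves in $A$ and dotted cobordisms in $A\times[0,1]$, with direct sums, grading shifts and images of idempotents adjoined. Its relations say that a sphere is $0$, a dotted sphere is $1$, two dots on one component give $0$, and a neck equals the sum of the two ways of cutting it and adding a dot. The degree of a cobordism is its Euler characteristic minus twice the number of dots. Let $O_j$ denote $j$ concentric essential circles.

We use the following description of $\cC$; see \cite{Ru} and \cite{HRW}. Every multicurve with $j$ essential circles is isomorphic to a direct sum of shifts of $O_j$. The morphisms $O_i\to O_j$ are spanned by dotted unions of annuli $S^1\times(\text{crossingless matching})$. In particular, they have degree at most $0$. The morphisms of degree $0$ form the Temperley--Lieb category with circle value $2$, whose idempotent completion is semisimple. Let $S_j$ be the summand of $O_j$ cut out by the Jones--Wenzl idempotent. The complementary idempotent is a sum of maps that factor through $O_{j-2}$. Each $O_i$ is a direct sum of objects $S_j$, and a morphism $S_i\to S_j$ of degree $0$ is zero if $i\ne j$ and a scalar if $i=j$.

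An oriented link diagram in $A$ gives a complex $[L]$ over $\cC$. By Gaussian elimination, $[L]$ is homotopy equivalent to a \emph{minimal complex}: a bounded complex of sums of shifts of the $S_j$, in which every nonzero entry of the differential has negative degree as a map between unshifted objects.

\begin{lem}\label{minimal}
The group $\AKh^p(L)$ has one summand, with annular degrees $j,j-2,\dots,-j$, for each copy of $S_j$ in degree $p$ of a minimal complex for $L$, and it is the direct sum of these.
\end{lem}

\begin{proof}
The annular TQFT sends $O_j$ to the $j$-th tensor power of the two-dimensional representation of $\mathfrak{sl}_2$, graded by weight, and $S_j$ to its irreducible summand of highest weight $j$ \cite{GLW}. It sends a dot on an essential circle to zero. Hence it kills every morphism $S_i\to S_j$ of negative degree, and so it kills the differential of a minimal complex.
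\end{proof}

\section{Khovanov homology of satellites of adequate knots}\label{sec sat}

In this section all multicurves have an even number of essential circles. We orient a multicurve $\Gamma$ as the boundary of the black part of the checkerboard coloring of $A\setminus\Gamma$ in which the inner boundary of $A$ is white. Cobordisms are oriented by the same rule. In particular, the orientations of the circles of $O_j$ alternate.

\subsection{A spectral sequence}
Let $D'$ be an oriented knot diagram, either in the plane or in $A$. Write $\sH$ for $\Kh$ in the first case and for $\AKh$ in the second. Let $g$ be the embedding of $V$ onto a neighborhood of the knot given by the blackboard framing. Put
\[\Phi^i(\Gamma)=\sH^i(g(\Gamma)),\]
where $i$ is the homological degree.

The embedding $g$ sends cobordisms of multicurves to oriented link cobordisms. These induce maps that preserve $i$ and the annular degree, and shift the quantum degree by the Euler characteristic. The maps are well defined up to sign by \cite{BN}, whose argument is local and so also applies in $A$; see \cite{GLW}. A dot acts by the basepoint operator. The relations of $\cC$ hold up to the signs of their terms, and the signs can be chosen so that each $\Phi^i$ is a graded linear functor on $\cC$. For diagrams in the plane this is \cite[Theorem B]{HRW}.

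Here is a choice of signs, in the spirit of \cite{Sa}, that covers both cases. All the maps are defined up to sign on the Khovanov complexes for the Frobenius algebra $\Q[T,X]/(X^2-T)$. Ours are obtained by setting $T=0$ and, in the annular case, passing to the associated graded complex. At $T=1$ every oriented diagram has Lee's canonical generator $\mathfrak s$. Choose the sign of a dot so that it fixes $\mathfrak s$. A cobordism with each component decorated by $(1+\text{dot})/2$ sends $\mathfrak s$ to a nonzero multiple of $\mathfrak s$ \cite[Section 4]{Ra}. Choose the sign of the cobordism so that this multiple is positive. The rule is compatible with composition. Evaluating the relations of $\cC$ on $\mathfrak s$, with the same decorations, shows that their signs are now correct.

\begin{prop}\label{ss}
Let $L\subset V$ be an oriented link of winding number zero. There is a spectral sequence converging to $\sH^{p+i}(g(L))$ with
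\[E_1^{p,i}=\Phi^i([L]^p),\qquad E_2^{p,i}=H^p(\Phi^i([L])).\]
Its differentials $E_r^{p,i}\to E_r^{p+r,i-r+1}$ preserve the quantum degree, and the annular degree if there is one. In the formula for $E_2$, one may replace $[L]$ by a minimal complex.
\end{prop}

\begin{proof}
Draw $L$ as the closure of a tangle on $u$ strands. A diagram of $g(L)$ is obtained by inserting this tangle into the $u$-fold parallel of $D'$. Filter its complex by the resolutions of the crossings of the tangle. The first page is the sum of the groups $\sH(g(\Gamma))$ over all resolutions $\Gamma$ of $L$. Each crossing of $D'$ gives $u^2$ crossings. Half of them are positive, both for the orientation of $L$ and for that of any $\Gamma$. So these crossings contribute the same grading shifts in both cases, and $E_1^{p,i}=\Phi^i([L]^p)$.

The edge maps of the first differential are the saddle maps, so they agree with those of $\Phi^i([L])$ up to sign. For both choices of signs the squares of the cube anticommute over $\Q[T]$, and the composites around a square are nonzero at $T=1$. The discrepancy is therefore a $\Z/2$-valued $1$-cocycle on the cube. It is a coboundary, so the two complexes are isomorphic. The last assertion holds because a linear functor preserves homotopy equivalences.
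\end{proof}

\subsection{Twisting the pattern}
Let $\tau\colon V\to V$ be the right-handed full twist along a meridian disk.

\begin{lem}\label{twist}
Let $L$ have winding number zero, put $d=d(L)$, and suppose that $\AKh^r(L;d)\ne0$. Then $\AKh^{r-td^2/2}(\tau^tL;d)\ne0$ for every $t\in\Z$.
\end{lem}

\begin{proof}
Let $D'\subset A$ be the core circle with kinks of total writhe $t$, so that $g(L)$ is isotopic to $\tau^tL$. Consider the part of $\Phi$ in annular degree $d$. It vanishes on $O_j$ and $S_j$ for $j<d$. On $O_d$, and hence on $S_d$, it is the top annular group of a closed $d$-strand braid. This group is one-dimensional, and is generated at the braid-like resolution. A full twist has $d^2/2$ crossings between oppositely oriented strands, so the generator has homological degree $-td^2/2$. Endomorphisms of $S_d$ of negative degree act on it by zero.

By Lemma \ref{minimal}, a minimal complex for $L$ contains only objects $S_j$ with $j\le d$, and it contains $S_d$ in degree $r$. So in annular degree $d$, the second page in Proposition \ref{ss} lies in the single row $i=-td^2/2$ and is nonzero at $p=r$.
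\end{proof}

\subsection{Crossingless patterns}\label{sub crossingless}
Let $D$ be a $1$-adequate diagram of a nontrivial knot, with $n$ crossings and with $s$ circles in its all-$1$ resolution. The number
\[\chi=s-n\]
is the Euler characteristic of the all-$1$ state surface. This is a connected surface bounded by the knot and it is not a disk, so $\chi\le0$. Let $D'$ be obtained from $D$ by adding $n$ positive kinks, and define $g$ and $\Phi$ from $D'$.

Let $M_j$ be the quotient of $\Phi^0(O_j)$ by the images of all morphisms $O_l\to O_j$ with $l<j$.

\begin{prop}\label{top}
For every even $j\ge0$, we have $\Phi^i(O_j)=0$ for $i>0$. Moreover, $M_j$ is nonzero and its highest quantum degree is $j\chi$.
\end{prop}

\begin{proof}
We use induction on $j$, the case $j=0$ being clear. Apply Proposition \ref{ss} to the closed negative braid $L=\tau^{-n}O_j$. Then $g(L)$ is the blackboard parallel $D^j$, with alternating orientations.

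The diagram $D^j$ has $p_0=nj^2/2$ crossings of each sign. It is $1$-adequate, with $js$ circles in its all-$1$ resolution \cite{LT}. So $\Kh(D^j)$ vanishes above homological degree $p_0$. All edge maps into the all-$1$ resolution are splittings, so its generator of highest quantum degree is not a boundary. Hence $\Kh^{p_0}(D^j)$ is nonzero, with highest quantum degree $js+p_0$.

The diagram of $L$ has $p_0$ positive and $p_0-nj$ negative crossings. The last term of $[L]$ lies in degree $p_0$, and it is $O_j$ with quantum shift
\[2p_0-(p_0-nj)=p_0+nj.\]
All other resolutions have fewer than $j$ essential circles. By induction, $E_1^{p,i}=0$ whenever $p<p_0$ and $i>0$. It follows that
\[\Kh^{p_0+i}(D^j)\cong E_2^{p_0,i}\qquad\text{for all }i\ge0.\]
For $i>0$ the right side is a shift of $\Phi^i(O_j)$, which must therefore vanish.

For $i=0$ the right side is the cokernel of the saddle maps into $O_j$ from the closures of the Temperley--Lieb generators. All $j-1$ generators occur, since $n\ge1$. Their closures have $j-2$ essential circles. Conversely, a union of annuli from $O_l$ to $O_j$ with $l<j$ contains an annulus joining two adjacent circles of $O_j$, and so it factors through one of these saddles. Thus $\Kh^{p_0}(D^j)$ is $M_j$ with quantum shift $p_0+nj$. The highest quantum degree of $M_j$ is then $js-nj=j\chi$.
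\end{proof}

\subsection{Arbitrary patterns}
We keep the notation of Section \ref{sub crossingless}.

\begin{prop}\label{extreme}
If $L\subset V$ has winding number zero, then $\Kh(g(L))$ and $\AKh(L)$ have the same highest homological degree.
\end{prop}

\begin{proof}
Let $\varphi_j$ be the projection of $\Phi^0(O_j)$ onto the part of $M_j$ of quantum degree $j\chi$. By Proposition \ref{top} it is nonzero. It vanishes on the summand complementary to $\Phi^0(S_j)$, so it is nonzero on $\Phi^0(S_j)$. We claim that
\begin{equation}\label{kill}
\varphi_j\circ\Phi^0(\psi)=0\quad\text{for every morphism }\psi\colon O_i\to O_j\text{ of negative degree.}
\end{equation}
By Proposition \ref{top} and induction on $i$, the space $\Phi^0(O_i)$ is spanned by elements $\Phi^0(\xi)y$, where $\xi\colon O_l\to O_i$ is homogeneous and $y\in\Phi^0(O_l)$ is homogeneous of quantum degree at most $l\chi$. If $l<j$, then $\Phi^0(\psi\xi)y$ is zero in $M_j$. If $l\ge j$, then its quantum degree is less than $l\chi\le j\chi$, because $\psi\xi$ has negative degree and $\chi\le0$. This proves \eqref{kill}.

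Let $B$ be a minimal complex for $L$, and let $B^r$ be its last nonzero term. By Lemma \ref{minimal}, $r$ is the highest homological degree of $\AKh(L)$. In Proposition \ref{ss} we have $E_2^{p,i}=0$ if $p>r$ or $i>0$. Hence $\Kh(g(L))$ vanishes above degree $r$, and
\[\Kh^r(g(L))\cong\operatorname{coker}\big(\Phi^0(B^{r-1})\to\Phi^0(B^r)\big).\]
Choose a summand $S_j$ of $B^r$. Projecting to this summand and applying $\varphi_j$ gives a nonzero map on $\Phi^0(B^r)$. Since $B$ is minimal, \eqref{kill} shows that this map vanishes on the image of $\Phi^0(B^{r-1})$. So the cokernel is nonzero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{breadth}]
We may assume that $K$ is nontrivial. Let $D$ be an adequate diagram of $K$, with $n_+$ positive and $n_-$ negative crossings, and let $n=n_++n_-$. Adding $n$ positive kinks to $D$ gives an embedding $g_+$ with framing $2n_+$. Adding $n$ negative kinks gives an embedding $g_-$ with framing $-2n_-$. Therefore
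\[L(K)=g_+(\tau^{-2n_+}L)=g_-(\tau^{2n_-}L).\]
Put $d=d(L)$ and choose $r$ with $\AKh^r(L;d)\ne0$. By Proposition \ref{extreme} and Lemma \ref{twist}, the highest homological degree of $\Kh(L(K))$ is at least $r+n_+d^2$. Taking mirror images reverses the homological gradings of $\Kh$ and $\AKh$, and the mirror of $D$ is also $1$-adequate. So Proposition \ref{extreme} shows that the lowest homological degree of $\Kh(L(K))$ equals that of $\AKh(\tau^{2n_-}L)$. By Lemma \ref{twist} this is at most $r-n_-d^2$. The difference is at least $nd^2\ge c(K)d^2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{dbound}]
Take a minimal diagram of $L(K)$, and add a nearby blackboard parallel copy with the opposite orientation. The result is a diagram of $L'(K)$ with $4c(L(K))$ crossings, where $L'\subset V$ is a union of two copies of $L$ and has winding number zero. By Proposition \ref{dprop}(c), $d(L')\ge2d(L)$. The difference between two homological degrees in the Khovanov complex of a diagram is at most its number of crossings. Theorem \ref{breadth} now gives $4c(L(K))\ge4d(L)^2c(K)$.
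\end{proof}

\section{Links carried by a triangulation}\label{sec flow}

Fix a pattern $P$ and put $\eta=\wrap(P)$. Let $\lambda\subset\partial V$ be the longitude given by the outer boundary circle of $A\times\{1/2\}$. Choose a simplicial triangulation of $V$ in which $P$ and $\lambda$ are subcomplexes. Let $G$ be its $1$-skeleton and let $\cE$ be its set of edges. We identify an edge with the corresponding basis vector of $\Z^\cE$.

\subsection{A supporting hyperplane}
For $w\in\Z_{\ge0}^\cE$, let $\Delta(w)$ be the maximum of $d(L)$ over all links $L$ carried by $G$ with at most $w_e$ strands along each edge $e$. Proposition \ref{dprop}(a), applied to a meridian disk transverse to $G$, bounds $\Delta$ by a linear function. By Proposition \ref{dprop}(c),
\[\Delta(w+w')\ge\Delta(w)+\Delta(w').\]
We note two freedoms in choosing a link that realizes $\Delta(w)$. First, the strands in a tube can be moved to any parallel positions, since this only changes the link in the vertex balls. Second, by adding split unknots that run along the tubes, we may assume that there are at least $w_e-1$ strands along each edge $e$.

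Fix $N\ge1$, and define $b\in\Z^\cE$ by
\[b_e=\begin{cases}N+1&\text{if }e\subset P,\\ N\eta+1&\text{if }e\subset\lambda,\\ 1&\text{otherwise.}\end{cases}\]

\begin{lem}\label{support}
There is a vector $a\in\R_{\ge0}^\cE$ such that $\Delta(w)\le a\cdot w$ for all $w$, and $\Delta(mb)/m\to a\cdot b$ as $m\to\infty$.
\end{lem}

\begin{proof}
By superadditivity, $\bar\Delta(w)=\lim_m\Delta(mw)/m$ exists and is at least $\Delta(w)$. The function $\bar\Delta$ is superadditive, homogeneous, and lies between $0$ and a linear function. It therefore extends to a homogeneous concave function on the open positive orthant. This orthant contains $b$, so there is a supporting linear function $a$ with $\bar\Delta\le a$ on the orthant and $\bar\Delta(b)=a\cdot b$. For any $w\in\Z_{\ge0}^\cE$ we obtain
\[0\le\Delta(w)\le\bar\Delta(w+b)-\bar\Delta(b)\le a\cdot w.\qedhere\]
\end{proof}

Fix such a vector $a$. Our aim is to show that $a\cdot b\ge2N\eta$. The next lemma converts operations on carried links into inequalities for $a$.

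\begin{lem}\label{test}
Let $Y\subset\Z^\cE$ be finite and let $\gamma\in\R$. Suppose that whenever all entries of $w$ are sufficiently large, there is an $x\in Y$ with $\Delta(w+x)\ge\Delta(w)+\gamma$. Then $a\cdot x\ge\gamma$ for some $x\in Y$.
\end{lem}

\begin{proof}
All entries of $b$ are positive. So there is an $\varepsilon>0$ such that, for large $m$, the hypothesis can be applied $\lfloor\varepsilon m\rfloor$ times in succession starting from $mb$. By Lemma \ref{support},
\[\Delta(mb)+\lfloor\varepsilon m\rfloor\gamma\le m\,a\cdot b+\lfloor\varepsilon m\rfloor\max_{x\in Y}a\cdot x.\]
Divide by $m$ and let $m\to\infty$.
\end{proof}

\subsection{The normal surface}

\begin{lem}\label{fourpoint}
For each face with edges $e,e',e''$ we have $a_e\le a_{e'}+a_{e''}$. For each tetrahedron, with any numbering $1,2,3,4$ of its vertices, we have
\[a_{13}+a_{24}\le\max\{a_{12}+a_{34},\ a_{14}+a_{23}\}.\]
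\end{lem}

\begin{proof}
Pushing one strand along $e$ across the face is an isotopy. Hence $\Delta(w-e+e'+e'')\ge\Delta(w)$ for large $w$, and Lemma \ref{test} with $\gamma=0$ gives the first inequality.

For the second, project the tetrahedron linearly onto a square with diagonals $13$ and $24$. Push one strand from each of these two edges into the tetrahedron. They form a single crossing. Its smoothings run along $12$ and $34$, or along $14$ and $23$. Apply Proposition \ref{dprop}(b) and Lemma \ref{test}, again with $\gamma=0$.
\end{proof}

\begin{lem}\label{normal}
For each $\theta\in(0,1)$ there are an integer $k\ge1$ and a two-sided, properly embedded normal surface $\Sigma\subset V$, whose edge weights $\sigma_e=|e\cap\Sigma|$ satisfy $|ka_e-\sigma_e|<\theta$ for all $e\in\cE$.
\end{lem}

\begin{proof}
By Dirichlet's theorem on simultaneous approximation, there are an integer $k'\ge1$ and $z\in\Z^\cE$ with $|k'a_e-z_e|<\theta/4$ for all $e$. The vector $z$ violates each inequality of Lemma \ref{fourpoint} by less than $1$. Being integral, it satisfies them all, and likewise $z\ge0$. So the vertices of each tetrahedron can be numbered so that
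\[z_{12}+z_{34}\le z_{13}+z_{24}=z_{14}+z_{23}.\]
Take $z_{13}+z_{24}-z_{12}-z_{34}$ quadrilaterals separating $\{1,2\}$ from $\{3,4\}$. At the vertices $1,2,3,4$ take, respectively,
\[z_{12}+z_{13}-z_{23},\quad z_{12}+z_{23}-z_{13},\quad z_{34}+z_{13}-z_{14},\quad z_{34}+z_{14}-z_{13}\]
triangles. These disks meet each edge $e$ in $2z_e$ points. The normal arcs in a face are determined by the edge weights, so the disks fit together to form a normal surface. Let $\Sigma$ be the frontier of its regular neighborhood, and let $k=4k'$.
\end{proof}

Fix $\theta$, $k$ and $\Sigma$ as in the lemma. A \emph{piece} is a component of the complement of $\Sigma$ in a face. We consider links $J$ in general position: they miss $G$, and they cross $\Sigma$ and the faces transversely at distinct points. Let $\ell(J)$ be the number of points in which $J$ meets the faces.

The next proof is a three-dimensional version of the Laurent expansion of a curve in the edges of a triangulated surface; compare \cite{Mu}.

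\begin{prop}\label{straighten}
Every such link $J$ satisfies
\[k\,d(J)\le|J\cap\Sigma|+2\theta\,\ell(J).\]
\end{prop}

\begin{proof}
Put $\ell=\ell(J)$, and let $Y$ be the finite set of $x\in\Z^\cE$ with
\[\|x\|_1\le2\ell\quad\text{and}\quad\sigma\cdot x\le|J\cap\Sigma|.\]
We verify the hypothesis of Lemma \ref{test} with $\gamma=d(J)$. That lemma then gives an $x\in Y$ with $k\,d(J)\le ka\cdot x\le\sigma\cdot x+\theta\|x\|_1$, as required.

Take the vertex balls to be disjoint from $J$ and $\Sigma$. Every piece is adjacent to an edge. So, without changing $|J\cap\Sigma|$ or $\ell$, we can slide each point $p$ where $J$ meets a face until it is close to an edge $e(p)$ of that face. Choose an arc $\beta_p$ in the face that passes through $p$, is parallel to $e(p)$, and joins the two vertex balls of $e(p)$. By placing the points at different distances from the edges, we make these $\ell$ arcs disjoint. The arc $\beta_p$ meets $\Sigma$ in $\sigma_{e(p)}$ points. Take the tubes thin enough to miss $J$ and these arcs.

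Let all entries of $w$ exceed $\ell$, and let $L$ realize $\Delta(w)$. For each $p$, move a separate strand of $L$ from the tube of $e(p)$ to the position $\beta_p$, perturbed within the face so that it misses $p$. The links $L$ and $J$ are now disjoint, and
\[d(L\cup J)\ge\Delta(w)+d(J)\]
by Proposition \ref{dprop}(c). Near each $p$, the arc $\beta_p$ and $J$ form a crossing. Smooth these $\ell$ crossings without decreasing $d$. After the smoothing, each of the two branches of $J$ at $p$ continues along one half of $\beta_p$ to a vertex ball. Push that half slightly into the tetrahedron containing the branch.

Outside the neighborhood of $G$, the link now consists of a tangle in each tetrahedron, with ends on the four vertex balls. In total these tangles have $\ell$ arcs, and possibly some closed components. They meet $\Sigma$ in
\begin{equation}\label{count}
|J\cap\Sigma|+\sum_p\sigma_{e(p)}
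\end{equation}
points.

The quadrilaterals of $\Sigma$ in any one tetrahedron have a single type. We can therefore project the tetrahedron onto a square, sending vertices to corners, so that its normal disks are the preimages of disjoint arcs. The triangles cut off corners, and the quadrilaterals separate two opposite sides. Put the tangle in general position for this projection and smooth all its crossings without decreasing $d$. This does not change the number \eqref{count}. Delete the closed components, which are split unknots, and push the arcs with both ends at one corner into that vertex ball.

Every remaining arc is parallel to a side or a diagonal of the square. These arcs can be isotoped into the tubes of the corresponding edges, and an arc that corresponds to an edge $e$ met $\Sigma$ at least $\sigma_e$ times. We obtain a link carried by $G$. Let $x_e$ be the number of strands added along $e$, minus the number of points $p$ with $e(p)=e$. Then $\|x\|_1\le2\ell$, and \eqref{count} gives $\sigma\cdot x\le|J\cap\Sigma|$. Thus $x\in Y$ and $\Delta(w+x)\ge\Delta(w)+d(J)$.
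\end{proof}

\subsection{Planar components}
Let $\nu$ be the number of components of $\Sigma$ that are planar and do not separate $V$. We now build a link that gets past all the other components by clasping across them. It is modeled on the chains of clasps studied in \cite{Ma}.

\begin{prop}\label{necklace}
There is a link $J$ with $d(J)\ge2$ and $|J\cap\Sigma|\le2\nu$ that meets each piece at most four times.
\end{prop}

\begin{proof}
Call the components of $V\setminus\Sigma$ \emph{regions}. Call a path or a loop \emph{short} if it meets each piece at most once. The faces cut a region $R$ into simply connected blocks, glued along pieces. The dual graph of this decomposition is connected and its fundamental group maps onto $\pi_1(R)$. Hence any two blocks of $R$ are joined by a short path in $R$, and $H_1(R)$ is generated by short loops.

Suppose that some short loop in a region has nonzero winding number. It does not lie in a ball, so it has $d\ge1$ by Proposition \ref{dprop}(d). By Proposition \ref{dprop}(c), we can take $J$ to be two parallel copies of it.

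Otherwise all loops in the regions are null-homotopic in $V$. Consider the graph with a vertex for each region and an edge for each component of $\Sigma$. By van Kampen's theorem, its fundamental group is the quotient of $\pi_1(V)$ by the images of the groups of the regions, and so is $\pi_1(V)=\Z$ itself. The graph thus has exactly one cycle, whose edges are the nonseparating components of $\Sigma$. In the universal cover $D^2\times\R\subset\R^3$ of $V$, the regions and surfaces along this cycle lift homeomorphically to a sequence
\[\dots,\ R_{i-1},\ \Sigma_i,\ R_i,\ \Sigma_{i+1},\ \dots\]
which is shifted by the deck transformations.

If all the $\Sigma_i$ are planar, take a short loop in $V$ that follows the cycle once. It meets $\Sigma$ in $\nu$ points and has winding number $\pm1$. As before, two parallel copies of it give $J$.

Suppose now that some $\Sigma_i$ has positive genus. Choose curves $x$ and $y$ on it with intersection number one. Their push-offs into $R_i$ and $R_{i-1}$ satisfy
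\[\operatorname{lk}(x^+,y^-)-\operatorname{lk}(y^+,x^-)=\pm1.\]
So the linking pairing between $H_1(R_i)$ and $H_1(R_{i-1})$ is nonzero, and there are short loops $\alpha_i^+\subset R_i$ and $\alpha_i^-\subset R_{i-1}$ with nonzero linking number. Choose such loops for every nonplanar $\Sigma_i$. If $\Sigma_i$ and $\Sigma_{i'}$ are consecutive nonplanar surfaces, join $\alpha_i^+$ to $\alpha_{i'}^-$ by a short path that crosses each of $\Sigma_{i+1},\dots,\Sigma_{i'-1}$ once and crosses no other lifted component of $\Sigma$. Make these choices equivariantly.

Project the loops and paths to $V$, and perturb them so that they are embedded and disjoint except at the ends of the paths. Replace each path by the band sum, along that path, of small meridians of the two loops that it joins. Let $J$ be the union of these band sums and the loops. It meets each nonseparating planar component twice and misses the rest of $\Sigma$. Each region contains at most two of the loops and one segment of a path. So $J$ meets each piece at most four times.

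The preimage of $J$ in the cover contains an infinite sequence of distinct closed components in which consecutive terms have nonzero linking number. If $J$ lay in a ball, the preimage of that ball would be a disjoint union of balls, each containing finitely many components. Components in different balls have linking number zero, so this is impossible. By Proposition \ref{dprop}(d), $d(J)>0$. All components of $J$ have winding number zero, so $d(J)$ is even. Hence $d(J)\ge2$.
\end{proof}

\begin{prop}\label{lower}
We have $a\cdot b\ge2N\eta$.
\end{prop}

\begin{proof}
Let $F$ be a nonseparating planar component of $\Sigma$. We first show that
\begin{equation}\label{cut}
|F\cap P|+\eta\,|F\cap\lambda|\ge2\eta.
\end{equation}
Some loop meets $F$ exactly once, so $F$ generates $H_2(V,\partial V)$. The boundary curves of $F$ that are essential in $\partial V$ are therefore an odd number of meridians, and each of them meets $\lambda$. If there are three or more, \eqref{cut} follows. If there is only one, cap off the other boundary curves by disks near $\partial V$, innermost first. This gives a meridian disk that meets $P$ in $|F\cap P|$ points. So $|F\cap P|\ge\eta$, and \eqref{cut} follows again. Summing over these components gives $\sigma\cdot b\ge2N\eta\nu$.

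Since $\sigma_e\le k(a_e+1)$, the number of pieces is at most $C_0k$, where $C_0$ depends only on the triangulation and on $a$. Apply Proposition \ref{straighten} to the link of Proposition \ref{necklace}. We find $2k\le2\nu+8\theta C_0k$, that is, $\nu\ge k(1-4C_0\theta)$. Therefore
\[a\cdot b\ \ge\ \frac{\sigma\cdot b-\theta\|b\|_1}{k}\ \ge\ 2N\eta(1-4C_0\theta)-\theta\|b\|_1.\]
None of $a$, $b$ and $C_0$ depends on $\theta$. Let $\theta\to0$.
\end{proof}

The large weight on $\lambda$ was needed only for \eqref{cut}. It remains to remove it.

\begin{proof}[Proof of Theorem \ref{flow}]
We use the graph $G$ above and $C=|\cE|$. Neither depends on $N$. By Lemma \ref{support} and Proposition \ref{lower}, for large $m$ there is a link $L'$ carried by $G$, with at most $mb_e$ strands along each edge $e$, such that $d(L')\ge m(2N\eta-1)$.

Let $U$ be the union of the balls and tubes belonging to $\lambda$. An edge that meets $\lambda$ without lying in it has $b_e=1$, because $P$ is disjoint from $\partial V$. So the tangle $L'\cap U$ has at most $2mC$ ends. Write $U=A'\times[0,1]$, where $A'$ is an annulus, so that $U\cap\partial V$ lies over the outer boundary circle of $A'$, the ends of the tangle lie over the inner one, and the tubes of $\lambda$ lie over sectors. Smooth all crossings of the resulting diagram in $A'$, and delete its trivial circles, without decreasing $d$.

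What remains in $A'$ is at most $mC$ arcs, surrounded by some number $h$ of essential circles. Every essential circle passes through each tube of $\lambda$, so $h\le m(N\eta+1)$. These circles can be pushed towards $\lambda$ until they are concentric circles in $A$ outside the projection of the rest of the link. Let $L$ be the rest of the link. By the case of equality in Proposition \ref{dprop}(c),
\[d(L)\ge d(L')-h\ge m(N\eta-2).\]
The arcs are parallel into the inner boundary of $A'$, so we can arrange that each passes through each tube of $\lambda$ at most once. Then $L$ has at most $mC$ strands along each edge of $\lambda$. The numbers of strands along the other edges have not increased.
\end{proof}

\section{Crossing number bounds}\label{sec cr}

The additional strands in Theorem \ref{flow} contribute a negligible number of crossings, which lets us combine that theorem with Corollary \ref{dbound}.

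\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $\eta=\wrap(P)\ge1$. Take $G$ and $C$ from Theorem \ref{flow}, and regard $V$ as a neighborhood of $K$. Isotope $S^3$ so that $P(K)$ projects to a minimal diagram, carrying $V$ and $G$ along. After a small perturbation we have a diagram of the spatial graph $G$ that contains this minimal diagram. Let $\mu$ be the number of its crossings that involve an edge outside $P$. This number does not depend on $N$.

Let $N\ge\max\{C,2\}$, and take $m$ and $L$ from Theorem \ref{flow}. Draw the strands of $L$ as blackboard parallels of the edges of $G$, moving any twisting into the vertex balls. Smooth all crossings in the vertex balls without decreasing $d$, and call the resulting link $L_1\subset V$. The crossings that remain come from the crossings of $G$, so
\[c(L_1(K))\le m^2(N+1)^2c(P(K))+\mu\,m^2C(N+1).\]
On the other hand, Corollary \ref{dbound} gives
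\[c(L_1(K))\ge d(L_1)^2c(K)\ge m^2(N\eta-2)^2c(K).\]
Cancelling $m^2$, we obtain
\[(N\eta-2)^2c(K)\le(N+1)^2c(P(K))+\mu C(N+1).\]
Divide by $N^2$ and let $N\to\infty$.
\end{proof}

We end with two remarks. First, the coefficient in Theorem \ref{main} is the right one for each individual pattern. Draw $P$ as the closure of a tangle on $\eta=\wrap(P)$ strands, with $\gamma$ crossings. If $K$ is adequate and the satellite $K'$ is formed with the blackboard framing of a minimal diagram of $K$, then
\[\eta^2c(K)\le c(K')\le\eta^2c(K)+\gamma.\]
So $c(K')$ is determined up to an error that does not depend on $K$.

Second, adequacy entered only through Corollary \ref{dbound}. If $K$ is any knot and $\kappa\ge0$ is a constant such that $c(L(K))\ge\kappa\,d(L)^2$ for all links $L\subset V$, then the proof above shows that $c(P(K))\ge\kappa\wrap(P)^2$ for all patterns $P$. We do not know whether one can always take $\kappa$ to be half the Jones diameter of $K$ studied in \cite{KL}.

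\begin{thebibliography}{99}

\bibitem{APS} M. Asaeda, J. Przytycki and A. Sikora, \emph{Categorification of the Kauffman bracket skein module of $I$-bundles over surfaces}, Algebr. Geom. Topol. 4 (2004).

\bibitem{BM} K. Baker and K. Motegi, \emph{The stable crossing number of a twist family of knots and the satellite crossing number conjecture}, arXiv:2404.05308.

\bibitem{BN} D. Bar-Natan, \emph{Khovanov's homology for tangles and cobordisms}, Geom. Topol. 9 (2005).

\bibitem{BS} J. Batson and C. Seed, \emph{A link-splitting spectral sequence in Khovanov homology}, Duke Math. J. 164 (2015).

\bibitem{FH} M. Freedman and Z.-X. He, \emph{Divergence-free fields: energy and asymptotic crossing number}, Ann. of Math. 134 (1991).

\bibitem{GLW} J. E. Grigsby, A. Licata and S. Wehrli, \emph{Annular Khovanov homology and knotted Schur--Weyl representations}, Compos. Math. 154 (2018).

\bibitem{HRW} M. Hogancamp, D. Rose and P. Wedrich, \emph{A Kirby color for Khovanov homology}, arXiv:2210.05640.

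\bibitem{HP} J. Hoste and J. Przytycki, \emph{The $(2,\infty)$-skein module of Whitehead manifolds}, J. Knot Theory Ramifications 4 (1995).

\bibitem{HTW} J. Hoste, M. Thistlethwaite and J. Weeks, \emph{The first 1,701,936 knots}, Math. Intelligencer 20 (1998).

\bibitem{JP} A. Jim\'enez Pascual, \emph{On wrapping number, adequacy and the crossing number of satellite knots}, arXiv:1712.05635.

\bibitem{KL} E. Kalfagianni and C. R. S. Lee, \emph{Jones diameter and crossing number of knots}, arXiv:2108.12391.

\bibitem{KMc} E. Kalfagianni and R. McConkey, \emph{Crossing numbers of cable knots}, arXiv:2309.03814.

\bibitem{Ket} S. Ketchell, \emph{The crossing number and arc index of satellite knots}, arXiv:2609.20900.

\bibitem{Kh} M. Khovanov, \emph{A categorification of the Jones polynomial}, Duke Math. J. 101 (2000).

\bibitem{Kir} R. Kirby (ed.), \emph{Problems in low-dimensional topology}, in Geometric Topology (Athens, GA, 1993), Amer. Math. Soc., 1997.

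\bibitem{KM} P. Kronheimer and T. Mrowka, \emph{Khovanov homology is an unknot-detector}, Publ. Math. IH\'ES 113 (2011).

\bibitem{La1} M. Lackenby, \emph{The crossing number of satellite knots}, Algebr. Geom. Topol. 14 (2014).

\bibitem{La2} M. Lackenby, \emph{Elementary knot theory}, arXiv:1604.03778.

\bibitem{LT} W. B. R. Lickorish and M. Thistlethwaite, \emph{Some links with non-trivial polynomials and their crossing-numbers}, Comment. Math. Helv. 63 (1988).

\bibitem{Ma} G. Martin, \emph{Annular Khovanov homology and meridional disks}, arXiv:2103.01269.

\bibitem{MS} J. Morgan and P. Shalen, \emph{Valuations, trees, and degenerations of hyperbolic structures, I}, Ann. of Math. 120 (1984).

\bibitem{Mu} G. Muller, \emph{Skein and cluster algebras of marked surfaces}, Quantum Topol. 7 (2016).

\bibitem{Ra} J. Rasmussen, \emph{Khovanov homology and the slice genus}, Invent. Math. 182 (2010).

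\bibitem{Ren} Q. Ren, \emph{A counterexample to the wrapping number conjecture}, arXiv:2609.11084.

\bibitem{Ru} H. Russell, \emph{The Bar-Natan skein module of the solid torus and the homology of $(n,n)$ Springer varieties}, Geom. Dedicata 142 (2009).

\bibitem{Sa} T. Sano, \emph{Fixing the functoriality of Khovanov homology: a simple approach}, J. Knot Theory Ramifications 30 (2021).

\bibitem{Stoi} A. Stoimenow, \emph{On the satellite crossing number conjecture}, J. Topol. Anal. 3 (2011).

\bibitem{Stong} R. Stong, \emph{The Jones polynomial of parallels and applications to crossing number}, Pacific J. Math. 164 (1994).

\bibitem{Xie} Y. Xie, \emph{Instantons and annular Khovanov homology}, Adv. Math. 388 (2021).

\bibitem{XZ} Y. Xie and B. Zhang, \emph{Instanton Floer homology for sutured manifolds with tangles}, arXiv:1907.00547.

\end{thebibliography}

\end{document}
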